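\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\UU}{\mathbb U}
\newcommand{\cc}[1]{\mathcal{#1}}
\newcommand{\e}{\mathrm e}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Mb}{\overline M}
\newcommand{\git}{/\!\!/}
\newcommand{\sol}{\mathsf s}
\DeclareMathOperator{\tot}{tot}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ob}{Ob}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{A Counterexample to the Crepant Transformation Conjecture}
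\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14N35; 14E05; 53D45}

\begin{abstract}
We construct two smooth projective sixfolds which differ by a family of Atiyah flops, and whose quantum connections converge but are not related by any analytic continuation. The crepant transformation conjecture is therefore false for general $K$-equivalences, already in genus zero. The two varieties are Fourier--Mukai partners, so the quantum connection up to analytic continuation is not a derived invariant either. The obstruction comes from two inequivalent cusps in the modular parametrization of Ap\'ery's numbers.
\end{abstract}

\maketitle

\section{Introduction}

Two smooth complex projective varieties $X_+$ and $X_-$ are \emph{$K$-equivalent} if there are birational morphisms $f_\pm\colon \tilde X\to X_\pm$ from a smooth projective variety with $f_+^*K_{X_+}=f_-^*K_{X_-}$. The crepant transformation conjecture, which goes back to Ruan \cite{Ru}, says that the Gromov--Witten theories of $X_+$ and $X_-$ are then two expansions of one analytic object.

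In genus zero it has two standard formulations. The first asks for a linear symplectic isomorphism $\UU$ matching Givental's Lagrangian cones after analytic continuation \cite{CIJ,CIT,CR}. The second asks for a flat connection, over a connected parameter space, which restricts to the quantum connections of $X_+$ and $X_-$ on two open subsets \cite{IriRuan}. Iritani's refinement \cite{IriInt,IriRuan} adds that the continuation should be induced by a Fourier--Mukai transform. Priddis, Shoemaker and Wen \cite{PSW} state the conjecture for arbitrary $K$-equivalences and prove it, with this refinement, for the $I$-functions of relative Grassmann flops.

We show that the conjecture is false in this generality. In our example the birational map is, near its exceptional locus, the simplest of the flops treated in \cite{PSW}.

\subsection{The flop}\label{ss:flop}

Let $S$ be the blow-up of $\PP^3$ along a line, and let $\cc O_S(1)$ be the pullback of the hyperplane bundle. Set
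\begin{equation}\label{e:local}
X^{\rm loc}_+=\tot\bigl((\cc O_{\PP^1}(-1)\boxtimes\cc O_S(-2))^{\oplus2}\to\PP^1\times S\bigr).
\end{equation}
This is a family of resolved conifolds over $S$. Flopping all of them gives a variety $X_-^{\rm loc}$. In the notation of \cite{PSW} this is the case $r=1$, $n=2$, $B=S$, $E=\cc O_S^{\oplus 2}$, $F=\cc O_S(2)^{\oplus2}$.

We place copies of this flop inside a projective variety in such a way that a flopping curve $\PP^1\times\{\pt\}$ has the same rational homology class as a general line of $S$. This global relation is what breaks the conjecture.

\subsection{Statement of theorem}

We write $H(X)$ for the even cohomology of $X$ with complex coefficients, and we set the Novikov variables equal to $1$. Suppose that the big quantum product $\star_\tau$ converges on a neighborhood $\cc D\subset H(X)$ of the large radius limit. The \emph{quantum connection} on the trivial $H(X)$-bundle over $\cc D\times\CC$ is
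\[
\nabla_a=\partial_a+z^{-1}a\star_\tau,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}\cc E\star_\tau+\mu,
\]
where $\cc E$ is the Euler vector field and $\mu=\frac12(\deg-\dim X)$.

\begin{Definition}\label{d:global}
Let $\Delta\subset\CC$ be a disc around $z=0$. A \emph{global quantum connection} for $X_+$ and $X_-$ consists of:
\begin{enumerate}
\item a connected complex manifold $\cc M$, not necessarily Hausdorff;
\item a holomorphic vector bundle on $\cc M\times\Delta$ with a flat meromorphic connection $\nabla$, such that $z^2\nabla_{\partial_z}$ and $z\nabla_a$, for $a$ tangent to $\cc M$, are holomorphic;
\item nonempty open sets $\cc M_\pm\subset\cc M$, linear subspaces $H^2(X_\pm)\subset P_\pm\subset H(X_\pm)$, open embeddings $\cc M_\pm\to\cc D_\pm\cap P_\pm$, and holomorphic isomorphisms over $\cc M_\pm\times\Delta$ with the quantum connections of $X_\pm$.
\end{enumerate}
\end{Definition}

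This asks for less than the conjecture does. It covers both small and big quantum cohomology, and it allows any path and any change of variables. It requires no compatibility with pairings or integral structures. Any finite chain of analytic continuations and local isomorphisms can be glued to such an $\cc M$.

\begin{Theorem}[Proposition~\ref{p:geom}, Lemma~\ref{l:conv} and Theorem~\ref{t:main}]\label{t:intro}
There exist smooth projective sixfolds $X_+$ and $X_-$ with the following properties.
\begin{enumerate}
\item There is a birational map $X_+\dashrightarrow X_-$ which, near each component of its exceptional locus, is analytically isomorphic to $X_+^{\rm loc}\dashrightarrow X_-^{\rm loc}$. It is a $K$-equivalence, and ${f_+}_*f_-^*\colon D^b(X_-)\to D^b(X_+)$ is an equivalence.
\item The big quantum products of $X_+$ and $X_-$ converge near the large radius limits.
\item There is no global quantum connection for $X_+$ and $X_-$.
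\end{enumerate}
\end{Theorem}

\begin{Corollary}[Corollary~\ref{c:cone}]
No degree-preserving isomorphism $\UU$ of Givental spaces which commutes with multiplication by $c_1$ identifies the Lagrangian cones of $X_+$ and $X_-$ after analytic continuation.
\end{Corollary}

Any strengthening of these formulations, such as Iritani's integral version, fails as well. The theorem also shows that the conjecture cannot be checked on a neighborhood of the exceptional locus.

Two statements are not affected. First, our $X_+$ and $X_-$ are not crepant resolutions of a common \emph{projective} variety (Remark~\ref{r:proj}). So the theorem says nothing against the conjecture under that extra hypothesis, or against the crepant resolution conjecture. Second, our obstruction concerns the analytic behavior of solutions at $z=0$. It does not rule out an isomorphism which is only formal in $z$, or an isomorphism of the underlying families of algebras.

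\subsection{Strategy of proof}

The variety $X_\pm$ is the blow-up of a minimal model $Y_\pm$ along a subvariety $A_\pm$ of codimension two. All rational curves of $Y_\pm$ lie in copies of $\PP^1\times\PP^3$ with normal bundle $\cc O(-1,-2)^{\oplus2}$. One component of the $J$-function of this local geometry is essentially
\[
\sum_{(d_1,d_2)\neq0}\frac{(d_1+2d_2-1)!^2}{d_1!^2\,d_2!^4}\,q_1^{d_1}q_2^{d_2}.
\]
For fixed $d_2\geq1$ the sum over $d_1$ is a rational function of $q_1$. The usual continuation across the flop uses this, taking $q_1$ from $0$ to $\infty$ while $q_2$ stays small.

In Section~\ref{s:geom} we construct $Y_\pm$ so that $q_1=q_2$ is forced. On this line the series is a double integral of $(1+q)\mathsf A(q)$, up to constants, where $\mathsf A$ is the generating function of Ap\'ery's numbers. The points $q=0$ and $q=\infty$ are inequivalent cusps of its modular parametrization. We deduce in Section~\ref{s:ap} that along every path to $q=\infty$ the series acquires a term $(\log q)^2$ with nonconstant coefficient.

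For $Y_\pm$ this is no contradiction, since $\UU$ may mix the components of the $J$-function. The blow-up prevents the mixing. It makes the connection irregular at $z=0$, and we show in Section~\ref{s:gw} that the solutions with a prescribed exponential behavior there correspond exactly to the classes on $Y_\pm$ which vanish on $A_\pm$. This condition is preserved by every analytic continuation. In Section~\ref{s:main} we use it to determine the change of variables and to exclude the term $(\log q)^2$.

\subsection{Relation to other work}

The conjecture is known for threefold flops \cite{LR}, toric wall crossings \cite{CIJ}, Grassmann flops \cite{LSW,PSW} and simple GIT wall crossings \cite{GYY}. McLean \cite{McL} proved a form of it for the small quantum products of birational Calabi--Yau manifolds. Lee, Lin, Qu and Wang \cite{LLQW,LLW} proved it for ordinary flops, and Chen and Tseng \cite{CT} proved the compatibility with the Fourier--Mukai transform for simple flops. An ordinary flop in \cite{LLW} comes with a flopping contraction in the sense of the minimal model program. Our example has the same local structure, but its flopping curve does not span an extremal ray, so that hypothesis cannot be dropped.

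Several ingredients have their origin elsewhere. The modular parametrization of Ap\'ery's numbers is due to Beukers \cite{Beu}. Its two cusps also appear in mirror symmetry for K3 surfaces of degree $12$ \cite{HLOY}. The idea of shrinking a local class group by changing the algebraization of a singularity goes back to Parameswaran and van Straten \cite{PvS}, although our construction is different. The use of a blow-up was suggested by Iritani's decomposition theorem \cite{IriBl}, which we do not need in the proof.

\section{Geometric setup}\label{s:geom}

\subsection{The local model}

Let $T=(\CC^*)^2$, with basic characters $h_1,h_2$ written additively. Let $T$ act on
\[
W=\CC^2_x\oplus\CC^2_y\oplus\CC^4_s\qquad\text{with weights}\qquad h_1,\quad -h_1-2h_2,\quad h_2,
\]
and put $\theta=h_1+h_2$. The semistable loci for $\theta$ and $-\theta$ are $\{x\neq0,s\neq0\}$ and $\{y\neq0,s\neq0\}$. Both quotients $Y_\pm^{\rm loc}=W\git_{\pm\theta}T$ are isomorphic to the total space of
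\[
N=\cc O(-1,-2)^{\oplus2}\to\PP^1\times\PP^3 .
\]
They resolve the affine quotient $Z^{\rm loc}=W\git T$, contracting the zero section to its only singular point. These resolutions are crepant because the weights sum to zero. The character $\theta$ gives $\cc O(1,1)$ on the zero section of $Y_+^{\rm loc}$ and $\cc O(-1,-1)$ on that of $Y_-^{\rm loc}$.

The subspace $\{s_1=s_2=0\}$ defines a subvariety $A^{\rm loc}\subset Z^{\rm loc}$. Its strict transform in $Y_\pm^{\rm loc}$ is smooth of codimension two, and meets the zero section transversally in $\PP^1\times(\text{line})$. Blowing it up gives the variety $X_\pm^{\rm loc}$ of Section~\ref{ss:flop}.

\subsection{An algebraization with small class group}

\begin{Lemma}\label{l:alg}
There exist a projective sixfold $\bar Z$ with one singular point $o$, an irreducible subvariety $\bar A$ smooth away from $o$, and projective resolutions $\bar Y_\pm\to\bar Z$ which are isomorphisms away from $o$, such that:
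\begin{enumerate}
\item near $o$, the data $(\bar Z,\bar A,\bar Y_\pm)$ are \'etale locally isomorphic to $(Z^{\rm loc},A^{\rm loc},Y_\pm^{\rm loc})$;
\item every line bundle on $\bar Y_\pm$ restricts to some $\cc O(k,k)$ on the exceptional $\PP^1\times\PP^3$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We realize $W$ as a slice in a factorial ${\rm GL}_2$-variety. Let $V=\CC^2$, $G={\rm GL}(V)$ and $\delta=\det V$. Define
\[
B=\bigl\{(\omega,p_+,p_-)\in\mathfrak{sl}(V)\oplus\delta\oplus\delta^{-1}\ \big|\ \omega^2=1-p_+^2p_-^2\bigr\}.
\]
In terms of the entries of $\omega$, this is the smooth hypersurface $bc=1-a^2-p_+^2p_-^2$. The right-hand side is irreducible, so $b$ is prime, and $\CC[B][b^{-1}]$ is factorial. Hence $B$ is factorial.

The map $(v,v')\mapsto(\omega v+p_+^2v',\ p_-^2v-\omega v')$ is an equivariant involution of trace zero of the trivial bundle over $B$ with fiber $V\oplus(V\otimes\delta^{-2})$. Let $\cc S$ be its $(-1)$-eigenbundle, which has rank two. The point $b_0=(\operatorname{diag}(1,-1),0,0)$ has the diagonal torus $T$ as stabilizer. The weights of $V$ are $h_1,h_2$, and those of $\cc S_{b_0}$ are $h_2,-h_1-2h_2$. As $G$ is connected, a linearization of the trivial line bundle on an irreducible $G$-variety is given by a character. So $\det\cc S$ is given by a character, and its weight at $b_0$ shows that $\det\cc S\cong\delta^{-1}$. Fix such an isomorphism and set
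\[
\cc V=\bigl\{(w_1,w_2,w_3,w_4)\in\tot(V^{\oplus2}\oplus\cc S^{\oplus2}\to B)\ \big|\ w_1\wedge w_2=p_+,\ w_3\wedge w_4=p_-\bigr\}.
\]
Zariski locally on $B$, the map $\cc V\to B$ is a pullback of $(\det,\det)\colon{\rm Mat}_2\times{\rm Mat}_2\to\CC^2$. It is therefore flat with normal integral fibers, and its generic fiber ${\rm SL}_2\times{\rm SL}_2$ is factorial. It follows that $\cc V$ is a normal affine variety whose class group is generated by pullbacks from $B$. Thus $\cc V$ is factorial.

Let $v_0=(b_0,0)$. Its orbit is closed and its stabilizer is $T$. The variety $\cc V$ is smooth at $v_0$, since the two equations eliminate $p_+$ and $p_-$. The normal space to the orbit is $V^{\oplus2}\oplus\cc S_{b_0}^{\oplus2}\cong W$. We take $s_1,s_2$ to be the second coordinates of $w_1,w_2$. On the locus $p_+=0$ we have $\omega^2=1$, so the $(+1)$-eigenspaces of $\omega$ form a line bundle there. Hence the invariant subvariety
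\[
\cc A=\{p_+=0,\ \omega w_1=w_1,\ \omega w_2=w_2\}\subset\cc V
\]
is smooth at $v_0$, with normal space $\{s_1=s_2=0\}$ to the orbit.

Apply Luna's slice theorem \cite{Luna} at $v_0$, choosing the \'etale map from the slice to $W$ so that $s_1$ and $s_2$ vanish on $\cc A$. Let $o\in\cc V\git G$ be the image of $v_0$. Over a small affine neighborhood $Z^\circ$ of $o$, the quotients $\cc V\git G$, $\cc A\git G$ and $\cc V\git_{\delta^{\pm1}}G$ are then \'etale locally the local model. Call them $Z^\circ$, $A^\circ$ and $Y^\circ_\pm$. We may assume that $A^\circ$ is irreducible and that $o$ is the only singular point.

A line bundle on $Y_\pm^\circ$ pulls back to a linearized line bundle on an open subset of the factorial variety $\cc V$. It is therefore given by a power of $\delta$. Since $\delta|_T=\theta$, it restricts to some $\cc O(k,k)$.

Finally, take a projective closure of $Z^\circ$, and resolve it and the closure of $A^\circ$ by blow-ups outside $Z^\circ$. This gives $\bar Z$ and $\bar A$. Gluing $Y_\pm^\circ$ to $\bar Z\setminus\{o\}$ gives $\bar Y_\pm$. Any extension of $\delta^{\pm1}$ to $\bar Y_\pm$ is ample over $\bar Z$, so $\bar Y_\pm$ is projective.
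\end{proof}

Numerical and rational homological equivalence agree for curves. So the lines in the two factors of $\PP^1\times\PP^3$ have the same class $\ell_\pm\in H_2(\bar Y_\pm,\QQ)$.

\subsection{The projective varieties}

We use the Lefschetz theorem in the following form \cite[Part~II, Section~1.2]{GM}. For a smooth irreducible quasi-projective variety of dimension $n$ in projective space, restriction to a general hypersurface section is bijective on $H^k$ for $k<n-1$, and injective for $k=n-1$. Recall also that removing a subset of codimension two from a smooth variety does not change $H^2$.

Let $D$ be an ample class on $\bar Z$. By the Lefschetz theorem, $H^2(\bar Y_\pm)$ embeds in the cohomology of a general surface section, as a Hodge substructure containing $D$. By the Hodge--Riemann relations, the form $\int abD^4$ on $H^2(\bar Y_\pm)$ is nondegenerate. Define $v_D\in H^2(\bar Y_+)$ by
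\[
\int v_D\,a\,D^4=a\cdot\ell_+\qquad\text{for all }a\in H^2(\bar Y_+).
\]
This is a nonzero rational $(1,1)$-class orthogonal to $D$. Hence $\int v_D^2D^4<0$.

The local model has a symmetry exchanging $+$ and $-$. The next lemma ensures that this symmetry does not extend to the intersection form. It is proved in Appendix~\ref{app}.

\begin{Lemma}\label{l:asym}
In Lemma~\ref{l:alg} one can choose $\bar Z$ so that $\int v_D^3D^3\neq0$ for some very ample $D$.
\end{Lemma}

\begin{Proposition}\label{p:geom}
There exist a projective sixfold $Z$ with finitely many singular points, an irreducible subvariety $A$, and projective resolutions $Y_\pm\to Z$ with the properties below. Here $A_\pm\subset Y_\pm$ is the strict transform of $A$, the variety $X_\pm$ is the blow-up of $Y_\pm$ along $A_\pm$, and $K_\pm=K_{Y_\pm}$.
\begin{enumerate}
\item Near each singular point, $(Z,A,Y_\pm)$ is analytically isomorphic to the local model. Elsewhere $A$ is smooth and $Y_\pm\to Z$ is an isomorphism.
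\item $Z$ contains no rational curves, and $K_Z$ is ample.
\item All lines in either factor of any exceptional $\PP^1\times\PP^3\subset Y_\pm$ have the same class $\ell_\pm\in H_2(Y_\pm,\QQ)$.
\item The form $\int abK_+^4$ on $H^2(Y_+)$ is nondegenerate. The class $v$ dual to $\ell_+$ satisfies $\int v^2K_+^4\neq0$ and $\int v^3K_+^3\neq0$.
\item $c_1(X_\pm)^6\neq0$, and multiplication by $c_1(X_\pm)^4$ is a bijection $H^2(X_\pm)\to H^{10}(X_\pm)$.
\end{enumerate}
Moreover, $X_+$ and $X_-$ satisfy part $(1)$ of Theorem~\ref{t:intro}.
\end{Proposition}

\begin{proof}
Embed $\bar Z\subset\PP^n$ by the class $D$ of Lemma~\ref{l:asym}. Let $Z$ be the intersection of the cone over $\bar Z$ with a very general hypersurface of degree $m\gg0$ in $\PP^{n+1}$. Such a hypersurface contains no rational curves \cite{Cle}. The projection $Z\to\bar Z$ is finite and flat of degree $m$, and it is \'etale over $o$. Let $A$ and $Y_\pm$ be the pullbacks of $\bar A$ and $\bar Y_\pm$. Bertini's theorem gives (1) and the irreducibility of $A$. By adjunction $K_Z$ is the pullback of $K_{\bar Z}+(m-1)D$, which gives (2).

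Apply the Lefschetz theorem to the total space of $\cc O(D)$ over $\bar Z\setminus\{o\}$. It shows that the pullback $H^2(\bar Y_\pm)\to H^2(Y_\pm)$ is bijective. This gives (3).

Let $\bar X_\pm$ be the blow-up of $\bar Y_\pm$ along the strict transform of $\bar A$, with exceptional divisor $\bar E$. Then $H^2(X_\pm)=H^2(\bar X_\pm)=H^2(\bar Y_\pm)\oplus\CC\bar E$. The two summands are orthogonal for the form $\int abD^4$, and $\int\bar E^2D^4=-D^4\cdot\bar A\neq0$. So this form is nondegenerate. Thus (4) and (5) hold on $\bar Y_+$ and $\bar X_\pm$ with $D$ in place of the canonical class, and they are open conditions on that class. Pullback multiplies intersection numbers by $m$, and both $K_\pm/m$ and $K_{X_\pm}/m$ tend to $D$ as $m\to\infty$. This proves (4) and (5).

By (1), the map $X_+\dashrightarrow X_-$ has the stated local form. Blowing up its exceptional locus on either side gives the same variety $\tilde X$, with discrepancy $1$ over both. So it is a $K$-equivalence. The functor ${f_+}_*f_-^*$ is an equivalence by the theorem of Bondal and Orlov \cite{BO} on standard flops; see \cite{BFR} for the version in families.
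\end{proof}

Let $\sigma\colon H^2(Y_+)\to H^2(Y_-)$ be the isomorphism obtained by restricting to the smooth locus of $Z$. Then
\begin{equation}\label{e:strict}
\sigma(K_+)=K_-,\qquad \sigma(a)\cdot\ell_-=-a\cdot\ell_+,\qquad \int\sigma(a)\sigma(b)\sigma(c)K_-^3=\int abcK_+^3 .
\end{equation}
The second equality holds because $a$ equals $(a\cdot\ell_+)\theta$ near the exceptional locus. The third holds because a multiple of $K_Z^3$ is represented by a threefold in the smooth locus.

\begin{Remark}\label{r:proj}
In $X_+$, the flopping curve is numerically equivalent to a general line of $S$. Such a line degenerates to the union of a fiber of $X_+\to Y_+$ and another curve. So a morphism to a projective variety which contracts the flopping curves must contract these fibers too, and it cannot be crepant.
\end{Remark}

\section{Gromov--Witten theory}\label{s:gw}

In this section and the next we drop the subscript $\pm$. Let $i\colon A\to Y$ be the center of the blow-up $\varphi\colon X\to Y$. Let $j\colon E\to X$ be the exceptional divisor, and let $\pi\colon E\to A$ be the projection. For $b\in H(A)$ and $v\in H(X)$ put
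\[
[b]=j_*\pi^*b,\qquad \nu(v)=\pi_*j^*v .
\]
Then $H(X)=\varphi^*H(Y)\oplus[H(A)]$, and $\nu(\varphi^*\alpha+[b])=-b$. We also have $\ker j^*=\varphi^*\ker i^*$. We write $\rho=c_1(X)$ and $\kappa=\varphi^*K$, so that $\rho=-\kappa-E$.

Let $\ell_E$ be the class of a fiber of $\pi$, and let $\ell$ also denote the class of a flopping curve in $X$. Decompose $\tau\in H(X)$ by degree as $\tau_0+\tau_2+\tau_{\geq4}$, and set
\[
t=t(\tau)=\varphi_*\tau_2\in H^2(Y),\qquad q=\e^{t\cdot\ell},\qquad Q=\e^{\tau_2\cdot\ell_E}.
\]

\subsection{The quantum product}

Since $Z$ has no rational curves, a nonconstant genus-zero stable map to $X$ is of one of two kinds. It either maps into a fiber of $\pi$, or projects to a nonconstant map to one of the exceptional components $F\cong\PP^1\times\PP^3$ of $Y$. In the second case it maps into $\tilde F=\varphi^{-1}(F)\cong\PP^1\times S$. In both cases its class is a nonnegative combination of $\ell_E$ and $\ell-\ell_E$.

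The bundle $N$ has no sections on a connected curve with nonconstant image in $F$. So for $d\neq0$ the spaces $H^1$ of its pullbacks form a vector bundle $\Ob$ on the smooth stack $\Mb_{0,n}(F,d)$. This stack is open and closed in the moduli space of $Y$, with virtual class $e(\Ob)$. In the same way, maps to $X$ of the second kind are parametrized by the spaces $\Mb_{0,n}(\tilde F,\beta)$, and the virtual class is that of $\tilde F$ capped with the pullback of $e(\Ob)$.

\begin{Lemma}\label{l:conv}
The positive multiples of $\ell_E$ contribute $\int_A\e^{\nu(\tau)}$ to the genus-zero potential of $X$. For small $\varepsilon>0$, the full potential converges on the convex domain
\[
\cc D=\{|Q|<\varepsilon,\ |q/Q|<\varepsilon,\ \|\tau_{\geq4}\|<\varepsilon\}.
\]
\end{Lemma}

\begin{proof}
The space $\Mb_{0,0}(X,k\ell_E)$ maps to $A$ and has virtual dimension $3+k$. By the string and divisor equations along the fibers of $\pi$, each insertion of $\tau$ contributes the pullback of $k\nu(\tau)$. For $k=1$ the space is $A$. For $k>1$ the integrals vanish, because $\dim A=4$.

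Let $X'$ be the projective completion of the vector bundle \eqref{e:local}. It is a smooth projective toric variety, and its divisor at infinity is nef. A connected curve which has degree zero on this divisor, and nonconstant image in $F$, lies in the zero section $\tilde F$. Also $H(X')\to H(\tilde F)$ is surjective. So the contribution of each $\tilde F$ is a subseries of the potential of $X'$, evaluated at a graded linear lift of $\tau|_{\tilde F}$. The big quantum cohomology of a smooth projective toric variety converges near the large radius limit \cite{CCIT,IriConv}, and the claim follows.
\end{proof}

Keeping only the multiples of $\ell_E$ in the quantum product gives an associative product
\begin{equation}\label{e:ext}
a\circ v=av+\bigl[\e^{\nu(\tau)}\nu(a)\nu(v)\bigr].
\end{equation}
If $v$ vanishes on every $\tilde F$, then $a\star v=a\circ v$. This applies to all $v\in\kappa H(X)$. In particular $\kappa\star v=\kappa v$ for all $v$, and $\cc E\star\pt=\tau_0\,\pt$.

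\begin{Lemma}\label{l:five}
Let $\Pi$ be the spectral projector of $\cc E\star$ for the eigenvalue $\tau_0$. For $a_1,\dots,a_5\in H^{>0}(X)$ and $v\in H(X)$,
\[
\Pi(a_1\star\cdots\star a_5\star\kappa v)=\frac{\int_Yt(a_1)\cdots t(a_5)K}{\int_YK^6}\,\kappa^6v .
\]
\end{Lemma}

\begin{proof}
We may compute in the ring $R=(H(X),\circ)$, which is an $H(Y)$-algebra. Put $w=\e^{\nu(\tau)}+c_1(N_{A/Y})$. This is a unit of $H(A)$ with constant term $Q$. By \eqref{e:ext} and the excess intersection formula,
\begin{equation}\label{e:brackets}
[b]\circ[b']=[wbb']-\varphi^*i_*(bb').
\end{equation}
So $\varphi^*H^{>0}(Y)$ and $[H^{>0}(A)]$ consist of nilpotent elements, and therefore $\cc E-\tau_0+E$ is nilpotent. Let $R_0$ be the factor of $R$ in which $\cc E-\tau_0$ is nilpotent. Then $E=[1]$ is nilpotent in $R_0$. On $\kappa H(X)$, the operator $\Pi$ is the projection to $R_0$, and it fixes the point class.

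Let $I\subset R_0$ be the ideal generated by $\varphi^*H^{\geq4}(Y)$. By \eqref{e:brackets} we have $[b]\equiv E^{\circ k}\circ[w^{-k}b]$ modulo $I$ for all $k$. Hence $[b]\in I$, and $a_l\equiv\varphi^*t(a_l)$ modulo $I$. On expanding $a_1\circ\dots\circ a_5\circ\kappa$, every term with a factor in $I$ lies in the ideal generated by $\varphi^*H^{\geq14}(Y)=0$. The remaining term is $\varphi^*(t(a_1)\cdots t(a_5)K)$.
\end{proof}

\subsection{Tame solutions}

Let $L(\tau,z)$ be the standard fundamental solution, so that the flat sections of the quantum connection are $Lz^{-\mu}z^\rho\gamma$ for $\gamma\in H(X)$; see \cite{IriInt,IriRuan}. It satisfies $L^{-1}v=z\partial_vJ_X$, where the $J$-function is given by
\[
\int_X\gamma\,J_X(\tau,z)=\int_X\gamma\,\e^{\tau/z}+\sum_{\beta\neq0}\sum_{n\geq0}\frac1{n!}\Bigl\langle\frac{\gamma}{z(z-\psi)},\tau,\dots,\tau\Bigr\rangle^X_{0,n+1,\beta}.
\]
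By a \emph{solution} we mean a flat section of the dual bundle, multivalued in $z$. The solutions are
\[
\sol_\gamma(v)=\int_X\gamma\cdot z^{-\rho}z^\mu L^{-1}v,\qquad\gamma\in H(X),
\]
and their monodromy around $z=0$ is $\gamma\mapsto\e^{-2\pi{\rm i}\rho}\gamma$.

\begin{Definition}
Let $u$ be a holomorphic function on the parameter space. A solution $\sol$ is \emph{tame with exponent $u$} if $z^3\e^{-u/z}\sol$ is a polynomial in $\log z$ whose coefficients are holomorphic along $z=0$. Its \emph{leading term} $\sol^{(0)}$ is then the value at $z=0$ of the coefficient of $(\log z)^0$.
\end{Definition}

These notions are preserved by holomorphic isomorphisms of connections. Tameness is the vanishing of certain Laurent coefficients, which depend holomorphically on the parameters. So on a connected parameter space, a solution which is tame on a nonempty open set is tame everywhere.

For $\alpha\in H(Y)$ and $t\in H^2(Y)$ define
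\[
\Phi_\alpha(t)=\int_Y\alpha\,J_Y(t,1).
\]
If $\alpha$ vanishes on every $F$, this is $\int_Y\alpha\,\e^t$. Thus $\Phi_\pt=1$, and $\Phi_\alpha(t)=\int_Y\alpha t$ for $\alpha\in H^{10}(Y)$.

\begin{Proposition}\label{p:tame}
Let $H^2(X)\subset P\subset H(X)$ be a linear subspace. On $\cc D\cap P$, the solution $\sol_\gamma$ is tame with exponent $\tau_0$ if and only if $\gamma=\varphi^*\alpha$ with $i^*\alpha=0$. In this case
\[
\sol_\gamma^{(0)}(v)=v_0\,\Phi_\alpha(t),
\]
where $v_0\in\CC$ is the degree zero part of $v$.
\end{Proposition}

\begin{proof}
\emph{Sufficiency.} Let $\alpha\in H^{2a}(Y)$ with $i^*\alpha=0$. We claim that
\begin{equation}\label{e:claim}
z^{6-a}\e^{-\tau_0/z}\int_X\varphi^*\alpha\,J_X\quad\text{is a polynomial in $z$ with constant term }\Phi_\alpha(t).
\end{equation}
The left-hand side is $z^3\e^{-\tau_0/z}\int\varphi^*\alpha\,z^\mu J_X$. Since $\rho$ preserves $\varphi^*\ker i^*$ and $\sol_\gamma(v)=z\partial_v\sol_\gamma(1)$, the claim gives both tameness and the leading term.

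Write $\tau_{\geq4}=\varphi^*\tau'+\tau''$ with $\tau''\in[H(A)]$. As $j^*\varphi^*\alpha=0$, the string and divisor equations give
\[
\e^{-\tau_0/z}\int_X\varphi^*\alpha\,J_X=\int_Y\alpha\,\e^{(t+\tau')/z}+\sum_{\beta\neq0}\sum_{n,n'}\frac{\e^{\tau_2\cdot\beta}}{n!\,n'!}\Bigl\langle\frac{\varphi^*(\alpha\e^{t/z})}{z(z-\psi)},(\varphi^*\tau')^{\otimes n},(\tau'')^{\otimes n'}\Bigr\rangle^X_{\beta}.
\]
No positive powers of $z$ occur here. The first term is $z^{a-6}(\int\alpha\e^t+O(z))$. Because $\ker i^*$ is an ideal, it remains to treat the invariants
\begin{equation}\label{e:inv}
\bigl\langle\psi^k\varphi^*\alpha,\ \varphi^*\alpha_1,\dots,\varphi^*\alpha_n,\ [b_1],\dots,[b_{n'}]\bigr\rangle_\beta^X,\qquad\alpha_l\in H^{\geq4}(Y),\quad \beta\neq0 .
\end{equation}
We must show that \eqref{e:inv} vanishes for $k>4-a$. For $k=4-a$ we must show that it vanishes unless $n=n'=0$ and $\beta$ is a multiple of $\ell$, and that it then equals $\langle\psi^k\alpha\rangle^Y_{\varphi_*\beta}$.

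Maps into the fibers of $\pi$ do not contribute, again because $j^*\varphi^*\alpha=0$. So we consider one component $F$ and one curve class $\beta$ on $\tilde F$, with image $d\neq0$ in $F$. Let
\[
r\colon\Mb_{0,1+n+n'}(\tilde F,\beta)\to\Mb=\Mb_{0,1+n}(F,d)
\]
be the morphism which composes with $\varphi$, forgets the last $n'$ points and stabilizes.

The class $\alpha|_F$ vanishes on $F\cap A=\PP^1\times(\text{line})$, so it is divisible by $h_2^2$. It is thus supported on the product of $\PP^1$ with a skew line, which is disjoint from $A$. Consequently the integral is supported on stable maps which send the first point outside $E$ and the last $n'$ points into $E$. For such a map, $r$ does not contract the component carrying the first point. Indeed, if this component is nonconstant, then it remains nonconstant in $F$. If it is constant, then the maximal connected contracted subcurve containing it has no forgotten points, and the adjacent components remain nonconstant in $F$. We may therefore replace $\psi$ by $r^*\psi$. The contribution to \eqref{e:inv} becomes
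\[
\int_{\Mb}\psi^k\ev_1^*\alpha\prod_{l=1}^n\ev_{l+1}^*\alpha_l\cdot e(\Ob)\cdot c,
\]
where $c\in H^*(\Mb)$ is Poincar\'e dual to the pushforward under $r$ of the last $n'$ insertions capped with the virtual class of $\tilde F$.

The cycle $e(\Ob)\cap[\Mb]$ has dimension $4+n$. So the integral vanishes unless $k\leq4-a-n$. If $k=4-a$, then $n=0$ and only the degree zero part of $c$ matters. This part can be computed on a dense open subset. Since $F$ is homogeneous and $F\cap A$ has codimension two, the maps which miss $A$ form such a subset. Over it, the pushforward vanishes unless $n'=0$ and $E\cdot\beta=0$, and in that case $r$ is an isomorphism. This proves \eqref{e:claim}.

\emph{Necessity.} Suppose that $\sol_\gamma$ is tame, and restrict to $\tau\in H^2(X)$. There $L^{-1}=\e^{\tau/z}\sum_\beta\e^{\tau\cdot\beta}L_\beta(z)$ for operators $L_\beta(z)$ independent of $\tau$. By homogeneity, for $v\in H^{2p}(X)$ the coefficient of $(\log z)^0$ in $z^3\sol_\gamma(v)$ is
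\[
\sum_\beta z^{p-\rho\cdot\beta}\,\e^{\tau\cdot\beta}\int_X\gamma\,\e^\tau L_\beta(1)v .
\]
The integrals are polynomials in $\tau$ of bounded degree, so each term with $\rho\cdot\beta>6$ vanishes separately. This applies to $\beta=k\ell_E$ for $k>6$. Define $\zeta$ by
\[
\int_X\zeta v=\sum_{k\geq0}Q^k\int_X\gamma\,Q^{-E}L_{k\ell_E}(1)v .
\]
Then $\zeta$ is a polynomial in $Q$ and $\log Q$. Keeping only the multiples of $\ell_E$ in the quantum differential equation gives $Q\partial_Q\zeta=-E\circ\zeta$, with the product taken at $\tau=-E\log Q$.

Put $\xi=-j^*E$ and $y=j^*\zeta=\sum_kQ^ky_k(\log Q)$. By \eqref{e:ext},
\[
Q\partial_Qy=\xi y-Q\,\xi\,\pi^*\pi_*y .
\]
Recall that $H(E)$ is free over $H(A)$ with basis $1,\xi$. Suppose that $y\neq0$, and let $y_k$ be its last nonzero coefficient. The coefficient of $Q^{k+1}$ in the equation gives $\pi_*y_k=0$. So $y_k=\pi^*b$ for a polynomial $b$ in $\log Q$. The coefficient of $Q^k$ then gives
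\[
kb+b'=0\qquad\text{and}\qquad b=\pi_*y_{k-1}.
\]
The first equation forces $b=0$ if $k>0$, and the second does so if $k=0$. Hence $y=0$. As $y_0=Q^\xi j^*\gamma$, we conclude that $\gamma\in\ker j^*=\varphi^*\ker i^*$.
\end{proof}

The next lemma restricts the leading terms of tame solutions which are single-valued in $z$.

\begin{Lemma}\label{l:onelog}
Let $\alpha\in H(Y)$ satisfy $i^*\alpha=0$ and $K\alpha=0$. Then
\[
\Phi_\alpha(t)=(\text{a polynomial in }t)+g_0(q)+g_1(q)\log q,
\]
where $g_0$ and $g_1$ are holomorphic near $q=0$.
\end{Lemma}

\begin{proof}
We first show that $\alpha\in H^{\geq6}(Y)$. We may assume that $\alpha$ is homogeneous of degree at most $4$. Let $Y'$ be a general very ample divisor on $Z$. It is a smooth projective fivefold on which $K$ is ample, so $\alpha|_{Y'}=0$ by the hard Lefschetz theorem. By the Lefschetz theorem, $\alpha$ vanishes on the smooth locus of $Z$. Hence $\alpha=\sum_Fc_F[F]$, where $[F]$ is the fundamental class. The restriction of this class to the surface $F\cap A$ is $c_F(h_1+2h_2)^2=4c_F\,\pt$. So $i^*\alpha=0$ gives $\alpha=0$.

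By the divisor equation, the coefficient of $q^d$ in $\Phi_\alpha$, for $d>0$, depends linearly on $(\alpha\e^t)|_F$. By Proposition~\ref{p:geom}(3) we have $t|_F=(h_1+h_2)\log q$. Since $\dim F=4$ and $\alpha\in H^{\geq6}(Y)$, at most one power of $\log q$ survives.
\end{proof}

\section{Analytic continuation: Ap\'ery's series}\label{s:ap}

Let
\[
\mathsf A(q)=\sum_{n\geq0}\mathsf A_nq^n=1+5q+73q^2+\cdots,\qquad\mathsf A_n=\sum_{k=0}^n\binom nk^2\binom{n+k}k^2 .
\]
Fix one exceptional component $\iota\colon F\to Y$, and set $\alpha_{\rm Ap}=\iota_*(h_2^2)\in H^8(Y)$. This class is represented by a surface in $F$ disjoint from $A$. Hence $i^*\alpha_{\rm Ap}=0$ and $K\alpha_{\rm Ap}=0$.

\begin{Lemma}\label{l:apery}
The function $\Phi_{\alpha_{\rm Ap}}$ depends only on $x=t\cdot\ell=\log q$. Writing it as $\Phi(x)$, we have
\[
3\Phi''(x)=2+4(1+q)\mathsf A(q).
\]
\end{Lemma}

\begin{proof}
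The restriction $\iota^*J_Y$ is the $J$-function of $\tot(N\to F)$. By the mirror theorem for concave bundles \cite{Giv},
\[
\iota^*J_Y(t,1)=q^{h_1+h_2}\sum_{d_1,d_2\geq0}q^{d_1+d_2}\frac{\prod_{k=0}^{d_1+2d_2-1}(h_1+2h_2+k)^2}{\prod_{k=1}^{d_1}(h_1+k)^2\prod_{k=1}^{d_2}(h_2+k)^4}.
\]
The mirror map is trivial, because every term with $(d_1,d_2)\neq0$ is divisible by $(h_1+2h_2)^2$. Pairing with $h_2^2$ gives
\[
\Phi=x^2+4\sum_{n\geq1}q^n\sum_{k=0}^nc_{n,k},\qquad c_{n,k}=\frac{(n+k-1)!^2}{(n-k)!^2\,k!^4}.
\]
We have $\mathsf A_n=\sum_k(n+k)^2c_{n,k}$ and $\mathsf A_{n-1}=\sum_k(n-k)^2c_{n,k}$. With $c_{n,n+1}=0$, we also have
\[
(k+1)^4c_{n,k+1}-k^4c_{n,k}=n^2(n^2-2k^2)c_{n,k}.
\]
Summing over $0\leq k\leq n$ shows that $\sum_k2k^2c_{n,k}=n^2\sum_kc_{n,k}$. Therefore $\mathsf A_n+\mathsf A_{n-1}=3n^2\sum_kc_{n,k}$, which is the claim.
\end{proof}

\begin{Proposition}\label{p:cusp}
No analytic continuation of $\Phi(x)$ from $\operatorname{Re}x\ll0$ to a half-plane $\operatorname{Re}x\gg0$ has the form
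\begin{equation}\label{e:form}
(\text{a polynomial in }x)+g_0(\e^{-x})+x\,g_1(\e^{-x}),
\end{equation}
with $g_0$ and $g_1$ holomorphic near $0$.
\end{Proposition}

\begin{proof}
The form \eqref{e:form} is preserved by differentiation. By Lemma~\ref{l:apery}, it is enough to prove the statement for $(1+\e^x)\mathsf A(\e^x)$.

On the upper half-plane $\mathbb H$, consider the eta quotients
\[
\mathsf q(w)=\biggl(\frac{\eta(w)\eta(6w)}{\eta(2w)\eta(3w)}\biggr)^{12},\qquad\mathsf Z(w)=\frac{\eta(2w)^7\eta(3w)^7}{\eta(w)^5\eta(6w)^5}.
\]
The first is a modular function for $\Gamma_0(6)$. It has simple zeros at the cusps $\infty$ and $0$, simple poles at the cusps $1/2$ and $1/3$, and no other zeros or poles. The second is a holomorphic modular form of weight $2$ for $\Gamma_0(6)$. Beukers \cite{Beu} showed that $\mathsf A(\mathsf q(w))=\mathsf Z(w)$ for $\operatorname{Im}w\gg0$.

The map $\mathsf q\colon\mathbb H\to\CC^*$ is surjective, and it is a covering outside a finite subset of $\CC^*$. After a small perturbation, a path of continuation therefore lifts to $\mathbb H$, and the identity $\mathsf A=\mathsf Z$ persists along it. At the end, for $\operatorname{Re}x\gg0$, the point $w$ is close to a cusp at which $\mathsf q$ has a pole. This cusp is not $\infty$. So it equals $g(\infty)$ for some $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in{\rm SL}_2(\ZZ)$ with $c\neq0$.

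Write $w=g(w_1)$ and $\mathsf Z_1=\mathsf Z|_2g$. Since the pole is simple, $\e^{-x}$ is a local coordinate at the cusp. Thus $\mathsf Z_1(w_1)$ is a holomorphic function of $\e^{-x}$, and $w_1$ is a nonzero multiple of $x$ plus a holomorphic function of $\e^{-x}$. The continuation is
\[
(1+\e^x)\mathsf A(\e^x)=(cw_1+d)^2\,\bigl(1+\mathsf q(gw_1)\bigr)\mathsf Z_1(w_1).
\]
This is a quadratic polynomial in $x$ with $2\pi{\rm i}$-periodic coefficients, and such coefficients are unique. The coefficient of $x^2$ is a nonzero multiple of $(1+\mathsf q(gw_1))\mathsf Z_1(w_1)$. This function is holomorphic on $\mathbb H$, is not identically zero, and vanishes where $\mathsf q(gw_1)=-1$. So it is not constant. In \eqref{e:form}, however, the coefficient of $x^2$ is constant.
\end{proof}

\section{The counterexample}\label{s:main}

We restore the subscripts $\pm$. Suppose that $X_+$ and $X_-$ have a global quantum connection over $\cc M$. We will reach a contradiction. We may shrink $\cc M_\pm$, pass to a covering of $\cc M$, and remove proper analytic subsets from $\cc M$, since none of this affects the assumption.

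\subsection{Comparison of leading terms}

Let $\cc U$ be the endomorphism induced by $-z^2\nabla_{\partial_z}$ along $z=0$. Over $\cc M_\pm$ it is $\cc E\star$. Remove the locus where the number of its distinct eigenvalues is not maximal, pass to the universal cover, and take $\cc M_\pm$ to be small balls. Then the eigenvalue $\tau_0$ on $\cc M_+$ extends to a holomorphic eigenvalue $u$ on $\cc M$, with holomorphic spectral projector $\Pi$.

Solutions over $\cc M_\pm$ now extend to all of $\cc M$. So there is a linear isomorphism
\[
U\colon H(X_-)\to H(X_+),\qquad\sol^-_\gamma=\sol^+_{U\gamma}.
\]
It commutes with the monodromy in $z$, and hence $U\rho_-=\rho_+U$. Proposition~\ref{p:geom}(5) gives
\[
\CC\,\pt=\im\rho_\pm^6,\qquad H^{\geq10}(X_\pm)=\im\rho_\pm^4\cap\ker\rho_\pm^2,
\]
so $U$ preserves these subspaces. Rescaling the isomorphism over $\cc M_-$, we may assume that $U(\pt)=\pt$.

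The solution $\sol_\pt$ is tame with exponent $u$ on $\cc M_+$, and hence everywhere. On $\cc M_-$ it satisfies $\sol_\pt(1)=z^{-3}\e^{\tau_0/z}$. Therefore $u=\tau_0$ on $\cc M_-$ as well. By Proposition~\ref{p:tame}, $U$ maps $\varphi_-^*\ker i_-^*$ onto $\varphi_+^*\ker i_+^*$. We also write
\begin{equation}\label{e:U}
U\colon\ker i_-^*\xrightarrow{\ \sim\ }\ker i_+^*
\end{equation}
for the induced map. It intertwines multiplication by $K_-$ and by $K_+$.

For $\alpha\in\ker i_\pm^*$, the leading term of $\sol^\pm_{\varphi^*\alpha}$ is proportional to that of $\sol_\pt$ on $\cc M_\pm$, and hence on $\cc M$. Let $\cc M^\circ$ be the complement of the zero locus of $\sol_\pt^{(0)}$. It is connected and contains $\cc M_\pm$. The ratio of the two leading terms is a holomorphic function on $\cc M^\circ$ which extends $\Phi^\pm_\alpha(t)$. We denote it by $\Phi_\alpha^\pm$. By construction,
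\begin{equation}\label{e:match}
\Phi^-_\alpha=\Phi^+_{U\alpha}\quad\text{on }\cc M^\circ,\qquad\alpha\in\ker i_-^*.
\end{equation}

Since $\dim A_\pm=4$, the space $\ker i_\pm^*$ contains $H^{\geq10}(Y_\pm)$. Taking $\alpha\in H^{10}(Y_\pm)$, we see that the coordinates $t$ on $\cc M_\pm$ extend to holomorphic maps $t_\pm\colon\cc M^\circ\to H^2(Y_\pm)$. By \eqref{e:match},
\begin{equation}\label{e:affine}
t_-=\lambda(t_+)+\text{constant},
\end{equation}
where the isomorphism $\lambda\colon H^2(Y_+)\to H^2(Y_-)$ is dual to the map induced by $U$ on $H^{\geq10}/\CC\,\pt$. As $U$ fixes $\pt$ and intertwines $K_-$ with $K_+$, we have $\lambda(K_+)=K_-$.

\subsection{The change of variables}

Define trilinear forms on $H^2(Y_\pm)$ by
\[
C_\pm(a,b,c)=\int abcK_\pm^3\Big/\int K_\pm^6 .
\]

\begin{Lemma}\label{l:cubic}
The map $\lambda$ carries $C_+$ to $C_-$.
\end{Lemma}

\begin{proof}
For a tangent vector $a$ of $\cc M$, let $\Theta(a)$ be the endomorphism $z\nabla_a|_{z=0}-du(a)$. These endomorphisms commute with each other, because $\nabla$ is flat. Over $\cc M_\pm$ we have $\Theta(a)=(a-a_0)\star$.

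Over $\cc M_\pm$, multiplication by $\kappa_\pm/z$ commutes with the connection. It extends to a flat endomorphism over $\cc M\times(\Delta\setminus\{0\})$. Its product with $z$ is holomorphic along $z=0$ over $\cc M_\pm$, and hence over $\cc M$. Denote the restriction of this product to $z=0$ by $\kappa_\pm$. By Lemma~\ref{l:five} and the identity theorem, both identities
\begin{equation}\label{e:five}
\Pi\,\Theta(a_1)\cdots\Theta(a_5)\,\kappa_\pm=\frac{\int dt_\pm(a_1)\cdots dt_\pm(a_5)K_\pm}{\int K_\pm^6}\,\kappa_\pm^6
\end{equation}
hold on all of $\cc M^\circ$.

Over $\cc M_\pm$, the pair $(\kappa_\pm,K_\pm)$ lies in the image of the bundle map $(\Theta,dt_\pm)$. It therefore does so wherever this bundle map has maximal rank. So at a general point of $\cc M_+$ there are tangent vectors $k_+$ and $k_-$ with $\Theta(k_\pm)=\kappa_\pm$ and $dt_\pm(k_\pm)=K_\pm$. By \eqref{e:affine}, both have image $K_+$ under $dt_+$ and image $K_-$ under $dt_-$.

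Let $a,b,c$ be tangent vectors at this point, with images $\bar a,\bar b,\bar c$ under $dt_+$. Apply the $+$ case of \eqref{e:five} to $(a,b,c,k_+,k_-)$, and the $-$ case to $(a,b,c,k_+,k_+)$. This gives
\[
C_+(\bar a,\bar b,\bar c)\,\kappa_+^6=\Pi\,\Theta(a)\Theta(b)\Theta(c)\,\kappa_+^2\kappa_-=C_-(\lambda\bar a,\lambda\bar b,\lambda\bar c)\,\kappa_-^6 .
\]
Taking $a=b=c=k_+$ shows that $\kappa_-^6=\kappa_+^6$, which is nonzero over $\cc M_+$. Since $dt_+$ is surjective there, the lemma follows.
\end{proof}

\subsection{Main theorem}

\begin{Theorem}\label{t:main}
The varieties $X_+$ and $X_-$ of Proposition~\ref{p:geom} have no global quantum connection.
\end{Theorem}

\begin{proof}
We continue with the assumption made at the start of this section. Let $\alpha_-\in H^8(Y_-)$ be the class $\alpha_{\rm Ap}$ of Section~\ref{s:ap}, and put $\alpha_+=U\alpha_-$. By \eqref{e:U} we have $i_+^*\alpha_+=0$ and $K_+\alpha_+=0$. So Lemma~\ref{l:onelog} applies to $\alpha_+$.

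Let $x_\pm=t_\pm\cdot\ell_\pm$. On $\cc M_-$ we have $\Phi^-_{\alpha_-}=\Phi(x_-)$, so $d\Phi^-_{\alpha_-}\wedge dx_-=0$ on $\cc M^\circ$. Choose a path in $\cc M^\circ$ from $\cc M_-$ to $\cc M_+$ along which $dx_-\neq0$. Along it, $\Phi^-_{\alpha_-}$ is locally a function of $x_-$, and so it defines an analytic continuation $\tilde\Phi$ of $\Phi$. By \eqref{e:match} and Lemma~\ref{l:onelog},
\begin{equation}\label{e:final}
\tilde\Phi(x_-)=(\text{a polynomial in }t_+)+g_0(\e^{x_+})+x_+\,g_1(\e^{x_+})
\end{equation}
for $t_+$ in an open subset of $H^2(Y_+)$. The right-hand side is holomorphic on a half-space $\operatorname{Re}x_+<\text{constant}$ containing this subset. By \eqref{e:affine}, $x_-$ is an affine function of $t_+$.

Suppose that some direction in $H^2(Y_+)$ fixes $x_+$ and moves $x_-$. The right-hand side of \eqref{e:final} is polynomial in that direction, so $\Phi$ would be a polynomial. This contradicts Lemma~\ref{l:apery}. Hence
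\[
x_-=-rx_++\text{constant}\qquad\text{for some }r\in\CC .
\]

Consider the automorphism $g=\sigma^{-1}\lambda$ of $H^2(Y_+)$. By \eqref{e:strict} and Lemma~\ref{l:cubic}, it fixes $K_+$, preserves $C_+$, and satisfies $g(a)\cdot\ell_+=r\,a\cdot\ell_+$. In particular it preserves the form $\int abK_+^4$. So the class $v$ of Proposition~\ref{p:geom}(4) satisfies $g^{-1}v=rv$. Since $C_+(v,v,K_+)$ and $C_+(v,v,v)$ are nonzero, we get $r^2=r^3=1$. Thus $r=1$.

Now restrict \eqref{e:final} to a line in $H^2(Y_+)$ on which $x_+$ is nonconstant. It continues $\tilde\Phi$ to a half-plane $\operatorname{Re}x_-\gg0$, where it has the form \eqref{e:form}. This contradicts Proposition~\ref{p:cusp}.
\end{proof}

\subsection{Lagrangian cones}

Let $\cc H_\pm=H(X_\pm)(\!(z^{-1})\!)$, graded with $\deg z=2$. Up to the sign of $z$, Givental's Lagrangian cone of $X_\pm$ is ruled by $z$ times its tangent spaces
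\[
\cc T_\pm(\tau)=L_\pm(\tau,z)^{-1}H(X_\pm)[z];
\]
see \cite{CIT,CR}. To continue the cone is to continue $L_\pm^{-1}$ along a path in $H(X_\pm)$. A $\CC(\!(z^{-1})\!)$-linear isomorphism $\UU\colon\cc H_-\to\cc H_+$ identifies the continued cones if $\UU\cc T_-(\tau)=\cc T_+(\tau')$ for a local biholomorphism $\tau\mapsto\tau'$ between the ends of two such paths.

\begin{Corollary}\label{c:cone}
No degree-preserving isomorphism $\UU$ with $\UU\rho_-=\rho_+\UU$ identifies the Lagrangian cones of $X_-$ and $X_+$ after analytic continuation.
\end{Corollary}

\begin{proof}
Suppose that $\UU$ exists. The quantum connections continue together with $L_\pm^{-1}$. The operator $L_+(\tau')\,\UU\,L_-(\tau)^{-1}$ maps $H(X_-)[z]$ onto $H(X_+)[z]$, so it and its inverse are polynomial in $z$. In the frame $L_\pm$, the quantum connection is given by $\partial_a$ and $z\partial_z+\mu-\rho_\pm/z$. By hypothesis $\UU$ intertwines these operators. So $L_+\UU L_-^{-1}$ is an isomorphism of the continued connections. Gluing neighborhoods of the two paths by $\tau\mapsto\tau'$ gives a global quantum connection, contrary to Theorem~\ref{t:main}.
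\end{proof}

\appendix
\section{Proof of Lemma~\ref{l:asym}}\label{app}

Start with any $\bar Z$ as in Lemma~\ref{l:alg} and any ample $D$. Let $\Gamma\subset\bar Y_+$ be a general complete intersection curve of very ample divisors. It misses the exceptional locus and the strict transform of $\bar A$. We may therefore blow it up in $\bar Z$ and in $\bar Y_\pm$ without affecting Lemma~\ref{l:alg}. Let $E_\Gamma$ be the exceptional divisor. For small rational $\varepsilon>0$, the class $D-\varepsilon E_\Gamma$ is ample.

Let $p_0(a)=\int a^6$ on $H^2(\bar Y_+)$. On the blow-up, the corresponding polynomial is
\[
p(a,y)=\int(a-\varepsilon yE_\Gamma)^6=p_0(a)-6\varepsilon^5y^5(a\cdot\Gamma)+\varepsilon^6y^6\deg N_\Gamma .
\]
We take derivatives of $p_0$ at $D$, and derivatives of $p$ at $(D,1)$. Up to a nonzero constant, the number we must make nonzero is $p'''(v,v,v)$, where $v=(p'')^{-1}\ell_+$.

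Put $v_0=(p_0'')^{-1}\ell_+$ and $\Gamma^\sharp=(p_0'')^{-1}\Gamma$, and write $v=(v_1,w)$. The equations for $v$ are
\[
v_1=v_0+30\varepsilon^5w\,\Gamma^\sharp,\qquad v_1\cdot\Gamma+\bigl(4D\cdot\Gamma-\varepsilon\deg N_\Gamma\bigr)w=0 .
\]
Hence $w=w_0+O(\varepsilon)$ with $w_0=-(v_0\cdot\Gamma)/(4D\cdot\Gamma)$. Substituting gives
\[
p'''(v,v,v)=p_0'''(v_0,v_0,v_0)+\varepsilon^5\Bigl(90\,w_0\,p_0'''(v_0,v_0,\Gamma^\sharp)+1080\,w_0^3\,(D\cdot\Gamma)\Bigr)+O(\varepsilon^6).
\]

The coefficient of $\varepsilon^5$ is a homogeneous rational function of the numerical class of $\Gamma$. Along $D\cdot\Gamma=0$ its first term has at most a simple pole. Its second term has a double pole there, because $v_0$ is a divisor class which is not proportional to $D$. So the function is nonzero. By the hard Lefschetz theorem, the rays spanned by complete intersection curves are Zariski dense in $N_1(\bar Y_+)$. We can therefore choose $\Gamma$ so that the coefficient is nonzero. Then $p'''(v,v,v)\neq0$ for all small $\varepsilon>0$, and a very ample multiple of $D-\varepsilon E_\Gamma$ has the required property. \qed

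\end{document}
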